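\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,thmtools,hyperref}

\newcommand{\defterm}[1]{\textbf{\boldmath #1}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sm}{\setminus}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ex}{ex}

\numberwithin{equation}{section}
\declaretheorem[style=plain,numberwithin=section]{theorem}
\declaretheorem[style=plain,sibling=theorem]{proposition}
\declaretheorem[style=plain,sibling=theorem]{corollary}
\declaretheorem[style=definition,sibling=theorem]{definition}
\declaretheorem[style=definition,qed=$\blacktriangleleft$,sibling=theorem]{example}

\begin{document}
\title{Promotion and random-to-random shuffling of linear extensions}
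\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyze two Markov chains on the linear extensions of a poset, promotion and random-to-random shuffling, by cutting linear extensions along their initial segments. For every poset with $n$ elements, a step of either chain contracts relative entropy by a factor of $1-1/n$. Both chains therefore mix in $O(n\log n)$ steps, and an almost uniform linear extension can be generated in time $O(n^2\log n)$, improving on $O(n^3\log n)$. We also prove that the second eigenvalue of random-to-random shuffling is at most $(1+1/n)(1-2/n)$, with equality exactly when the poset is disconnected. These results settle the two conjectures of Ayyer, Schilling and Thi\'ery on this chain.
\end{abstract}
\maketitle

\section{Introduction}

Counting the linear extensions of a poset is $\#P$-complete \cite{BW}, yet one can generate an almost uniform linear extension in polynomial time \cite{DFK}. The standard method, due to Karzanov and Khachiyan \cite{KK}, repeatedly exchanges two adjacent incomparable elements. Bubley and Dyer \cite{BD} showed that a version of this walk mixes in $O(n^3\log n)$ steps on any poset with $n$ elements. Wilson \cite{Wilson} proved the same bound for the original walk and showed that its order is best possible, and Huber \cite{Huber} obtained exact samples in the same expected time. We know of no faster method for general posets.

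Ayyer, Schilling and Thi\'ery \cite{AST} proposed a chain with longer moves, which specializes to the random-to-random card shuffle when the poset is an antichain. They made two conjectures: that its second eigenvalue is at most $(1+1/n)(1-2/n)$, with equality for disconnected posets, and that its mixing time is $O(n\log n)$. For the antichain both statements are known. Dieker and Saliola \cite{DS} found the whole spectrum, and the mixing time is asymptotic to $\frac34n\log n$ by work of Subag \cite{Subag} and Bernstein and Nestoridi \cite{BN}. The spectrum comes from the representation theory of the symmetric group, which does not apply to a general poset because the elementary moves violate the braid relations. A closely related chain is the \emph{promotion chain} of Ayyer, Klee and Schilling \cite{AKS}, a generalization of the Tsetlin library. They found its stationary distribution for all posets, and its eigenvalues for rooted forests.

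In place of a group action we cut linear extensions along their initial segments. A similar cut appears in the work of Castillo, Martin and Samper \cite{CMS}. They pair a possibly unbounded generalized permutahedron with a compatible linear order, and allow the pair to be cut only along an initial segment of that order. For the cone of a poset, the compatible orders are the linear extensions. Each cut is respected by all of the elementary moves but one, so both chains can be studied by induction over initial segments. The proofs below are self-contained.

Theorem~\ref{thm:entropy} states that on every poset, and for arbitrary positive weights, promotion contracts relative entropy by a factor of $1-x_{\min}$, where $x_{\min}$ is the smallest weight. It follows that promotion with uniform weights and random-to-random shuffling both mix in at most $(1+o(1))\,n\log n$ steps (Corollary~\ref{cor:mixing}). This proves the mixing conjecture of \cite{AST} and gives a sampler with running time $O(n^2\log n)$ (Corollary~\ref{cor:sampling}). As in Morris's work on card shuffling \cite{Morris}, we split the entropy over positions. The difficulty is that, unlike for a deck of cards, the element that promotion brings to the end need not have its stationary distribution. We record the discrepancy in an \defterm{exit vector}, which is a point of a certain generalized permutahedron, and control it with a potential function modeled on Gurvits's capacity \cite{Gurvits}.

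Theorem~\ref{thm:gap} proves the eigenvalue conjecture, and shows that the inequality is strict for connected posets. Its proof is a quadratic counterpart of the same induction. It uses a martingale decomposition in the manner of Lu and Yau \cite{LY}, together with an identity that propagates information from subposets with three elements. That step is in the spirit of Kassabov's angle criterion \cite{Kassabov}, Oppenheim's trickling-down theorem \cite{Oppenheim}, and the combinatorial atlas of Chan and Pak \cite{CP}.

\section{Background and notation}\label{sec:background}

Throughout, $P$ is a poset with $n\geq2$ elements, and logarithms are natural. We refer to \cite{Stanley} for promotion, to \cite{AA,CMS} for generalized permutahedra, and to \cite{CT} for entropy.

\subsection{Posets and linear extensions}

An \defterm{ideal} of $P$ is a downward closed subset $I$, regarded as an induced subposet, and $\max I$ is its set of maximal elements. A poset is \defterm{connected} if its Hasse diagram is connected. A \defterm{linear extension} of $P$ is a word $w=w_1\cdots w_n$ that lists the elements so that $p$ comes before $q$ whenever $p<q$. The set of linear extensions is $\LL(P)$.

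For $1\leq i<n$, the involution $\tau_i$ of $\LL(P)$ exchanges $w_i$ and $w_{i+1}$ if they are incomparable, and fixes $w$ otherwise. Clearly $\tau_i$ and $\tau_j$ commute if $|i-j|\geq2$. We use two standard facts: any two linear extensions are joined by a sequence of these involutions, and if $q$ covers $p$, then $p$ and $q$ are consecutive in some linear extension.

For $2\leq m<n$, let $\CC_m$ be the set of $w\in\LL(P)$ such that $\{w_{m-1},w_m,w_{m+1}\}$ induces a connected subposet. Both $\CC_m$ and its complement are stable under $\tau_{m-1}$ and $\tau_m$.

\begin{proposition}\label{prop:three}
The involutions $\tau_{m-1}$ and $\tau_m$ commute on $\CC_m$. On the complement of $\CC_m$ they satisfy $\tau_{m-1}\tau_m\tau_{m-1}=\tau_m\tau_{m-1}\tau_m$.
\end{proposition}

\begin{proof}
A connected poset with three elements has a least or a greatest element, so one of the two involutions is trivial on its linear extensions. A disconnected one is either an antichain, where the involutions permute three positions, or a chain with two elements together with an isolated point, where they act as adjacent transpositions on the position of that point.
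\end{proof}

\subsection{Ordered poset cones}

The cone $\pp_P\subseteq\Rr^P$ generated by the vectors $\ee_p-\ee_q$ with $p<q$ is an extended generalized permutahedron \cite{AA}. The linear functionals bounded above on $\pp_P$ form the \defterm{order cone}
\[
C_P=\{t\in\Rr^P:\ t_p\leq t_q\text{ whenever }p\leq q\},
\]
which is the union of the chambers $\{t_{w_1}\leq\cdots\leq t_{w_n}\}$ for $w\in\LL(P)$. Thus the linear extensions of $P$ are the orders that may be paired with $\pp_P$ in the Hopf monoid $\mathbf{OGP}_+$ of \cite{CMS}. The coproduct there cuts $w$ into an \defterm{initial segment} $w_{\leq m}=w_1\cdots w_m$ and a \defterm{tail} $w_{>m}=w_{m+1}\cdots w_n$.

The initial segment is a linear extension of the ideal $I_m(w)=\{w_1,\dots,w_m\}$. An \defterm{$m$-fiber} is the set of all linear extensions with a given tail $w_{>m}$. The tail determines $I=I_m(w)$, and $w\mapsto w_{\leq m}$ identifies the fiber with $\LL(I)$. The following compatibility is immediate from the definitions.

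\begin{proposition}\label{prop:local}
If $i<m$, then $\tau_i$ preserves each $m$-fiber, and acts on it as the involution $\tau_i$ of $\LL(I)$. If $i>m$, then $\tau_i$ maps each $m$-fiber bijectively onto an $m$-fiber.
\end{proposition}

Fix \defterm{weights} $x_p>0$ for $p\in P$, with sum $1$. Write $x_{\min}$ for the smallest weight and $x(I)=\sum_{p\in I}x_p$. For an ideal $I$ and $s\in\Rr^{\max I}$, define
\begin{equation}\label{eq:Z}
Z_I(s)=\int_{\{t\in C_I:\ t_z\leq s_z\text{ for all }z\in\max I\}}\exp\Big(\sum_{p\in I}x_pt_p\Big)\,dt,
\end{equation}
with $Z_\emptyset=1$. This function is finite, positive and continuous. Integrating over one chamber at a time, beginning with the smallest coordinate, gives
\[
Z_P(0)=\sum_{w\in\LL(P)}\ \prod_{m=1}^n\frac1{x(I_m(w))}.
\]
Hence we have a probability distribution on $\LL(P)$,
\begin{equation}\label{eq:nu}
\nu(w)=\frac1{Z_P(0)}\prod_{m=1}^n\frac1{x(I_m(w))}.
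\end{equation}
For the \defterm{uniform weights} $x_p=1/n$, it is the uniform distribution.

\subsection{Relative entropy}

For probability distributions $\mu,\mu'$ on a finite set, the \defterm{relative entropy} is $\KL\mu{\mu'}=\sum_w\mu(w)\log(\mu(w)/\mu'(w))$. The \emph{data processing inequality} says that it cannot increase when the same map, or the same stochastic matrix, is applied to both distributions. \emph{Pinsker's inequality} says that the total variation distance is at most $(\KL\mu{\mu'}/2)^{1/2}$.

Put $\varphi(a)=a\log a$ and $B(a,c)=a\log(a/c)-a+c$, with $\varphi(0)=0$ and $B(0,c)=c$. Then $B\geq0$. If $\lambda>0$ and $\lambda',a,a'\geq0$, and if $(\lambda+\lambda')c=\lambda a+\lambda'a'$, then expanding gives
\begin{equation}\label{eq:bregman}
\lambda\varphi(a)+\lambda'\varphi(a')-(\lambda+\lambda')\varphi(c)
=\lambda B(a,c)+\lambda'B(a',c)\geq\lambda B(a,c).
\end{equation}
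Terms with coefficient $\lambda'=0$ are omitted.

\section{Markov chains on linear extensions}\label{sec:chains}

\subsection{The promotion chain}

Let $p=w_i$. The \defterm{promotion} $\partial_pw$ is obtained from $w$ by applying $\tau_i,\tau_{i+1},\dots,\tau_{n-1}$, in this order. The element $p$ travels to the right until it meets a larger element, which then travels in its place, and so on to the end of the word. For $i=1$ this is Sch\"utzenberger's promotion.

\begin{definition}[\cite{AKS}]
The \defterm{promotion chain} moves from $w$ to $\partial_pw$, where $p$ is chosen with probability $x_p$. We write $K$ for its transition matrix.
\end{definition}

We will follow a promotion one position at a time. Let $W$ have distribution $\mu$, and choose $p$ independently with probability $x_p$. If $p=W_i$ with $i\leq m$, apply only $\tau_i,\dots,\tau_{m-1}$. Let $\mu_m(w)$ be the probability that $i\leq m$ and that the result is $w$. Then $\mu_n=\mu K$, and
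\begin{equation}\label{eq:flow}
\mu_m(w)=x_{w_m}\mu(w)+\mu_{m-1}(\tau_{m-1}w),
\end{equation}
where the last term is absent for $m=1$. The next proposition recovers the stationary distribution found in \cite{AKS}.

\begin{proposition}\label{prop:stationary}
We have $\nu_m(w)=x(I_m(w))\,\nu(w)$, and $\nu_m$ is invariant under $\tau_m$ for $m<n$. In particular, $\nu K=\nu$.
\end{proposition}

\begin{proof}
The involution $\tau_m$ changes no ideal $I_k(w)$ with $k\neq m$. By \eqref{eq:nu}, the function $x(I_m(w))\nu(w)$ is therefore invariant under $\tau_m$. The formula for $\nu_m$ follows from \eqref{eq:flow} by induction.
\end{proof}

\subsection{The random-to-random chain}

\begin{definition}[\cite{AST}]
The \defterm{random-to-random chain} chooses $i,j\in\{1,\dots,n\}$ uniformly and independently, and applies $\tau_i,\dots,\tau_{n-1}$ followed by $\tau_{n-1},\dots,\tau_j$. We write $M$ for its transition matrix.
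\end{definition}

On an antichain this moves the card in position $i$ to position $j$. Regard each $\tau_i$ as a symmetric permutation matrix, and set
\begin{equation}\label{eq:A}
A_1=1,\qquad A_{m+1}=1+\tau_mA_m.
\end{equation}
Then $A_n=\sum_{i=1}^n\tau_{n-1}\cdots\tau_i$. For uniform weights, with $^*$ denoting the transpose, we have
\begin{equation}\label{eq:M}
K=\frac1nA_n^*,\qquad M=KK^*=\frac1{n^2}A_n^*A_n.
\end{equation}
In particular, $M$ is symmetric and positive semidefinite.

\section{Exit vectors}\label{sec:exit}

This section concerns the element that promotion carries to the end of an initial segment. Its outcome, Corollary~\ref{cor:hook}, is the main ingredient in the entropy estimate.

\begin{definition}
Let $I$ be an ideal, $u\in\LL(I)$ and $p\in I$. The \defterm{exit} $\ex_u(p)$ is the last letter of $\partial_pu$, computed in the poset $I$. The \defterm{exit vector} of $u$ is
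\[
b(u)=\sum_{p\in I}x_p\,\ee_{\ex_u(p)}\in\Rr^{\max I}.
\]
\end{definition}

Since $\ex_u(p)$ is maximal in $I$ and $\ex_u(p)\geq p$, every exit vector lies in the generalized permutahedron
\[
\qq_I=\sum_{p\in I}x_p\operatorname{conv}\{\ee_z:\ z\in\max I,\ z\geq p\}.
\]

Exit vectors can be built up along initial segments. For $z\in\max I$, define a map $r_z:\max(I\sm z)\to\max I$ by $r_z(y)=z$ if $y<z$, and $r_z(y)=y$ otherwise. Define an affine map $\rho_z:\qq_{I\sm z}\to\qq_I$ by
\[
\rho_z(b)=x_z\ee_z+\sum_{y\in\max(I\sm z)}b_y\,\ee_{r_z(y)}.
\]
Let $u\in\LL(I\sm z)$ and $p\neq z$. In the promotion of $p$ in the word $uz$, the last involution compares $\ex_u(p)$ with $z$, so $\ex_{uz}(p)=r_z(\ex_u(p))$. Since $\ex_{uz}(z)=z$, we get
\begin{equation}\label{eq:exit}
b(uz)=\rho_z(b(u)).
\end{equation}

\begin{definition}
The \defterm{potential} of a point $b\in\qq_I$ is
\[
S(I,b)=\sup_{s\in\Rr^{\max I}}\big(\log Z_I(s)-\ip bs\big).
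\]
For the empty ideal, the potential is $0$.
\end{definition}

The potential is finite. Indeed, choose a maximal element $z(p)\geq p$ for each $p\in I$, and let $b=\sum_px_p\ee_{z(p)}$. Keeping only the constraints $t_p\leq s_{z(p)}$ in \eqref{eq:Z} shows that $\log Z_I(s)\leq\ip bs-\sum_{p\in I}\log x_p$. Every point of $\qq_I$ is a convex combination of such points $b$. Together with the choice $s=0$, this gives
\begin{equation}\label{eq:S-bounds}
\log Z_I(0)\leq S(I,b)\leq\sum_{p\in I}\log\frac1{x_p}\qquad\text{for all }b\in\qq_I.
\end{equation}

\begin{proposition}\label{prop:potential}
Let $I$ be a nonempty ideal and $\theta$ a probability distribution on $\max I$. Choose $b^z\in\qq_{I\sm z}$ for each $z$ in the support of $\theta$, and let $b=\sum_z\theta_z\rho_z(b^z)$. Then
\[
S(I,b)+\sum_z\theta_z\log b_z\leq\sum_z\theta_z\,S(I\sm z,b^z),
\]
where the sums run over the support of $\theta$.
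\end{proposition}

\begin{proof}
Fix $z\in\max I$, and integrate over $t_z$ last in \eqref{eq:Z}. This gives
\[
Z_I(s)=\int_{-\infty}^{s_z}e^{x_z\sigma}\,Y(\sigma)\,d\sigma.
\]
Here $Y(\sigma)$ is the integral of $\exp(\sum_{p\neq z}x_pt_p)$ over those $t\in C_{I\sm z}$ that satisfy $t_y\leq\sigma$ for $y<z$ and $t_y\leq s_y$ for $y\in(\max I)\sm z$. The function $Y$ is continuous. When $\sigma=s_z$, its constraints include $t_y\leq s_{r_z(y)}$ for every $y\in\max(I\sm z)$. Therefore
\[
0<\frac{\partial Z_I}{\partial s_z}(s)=e^{x_zs_z}Y(s_z)\leq e^{x_zs_z}Z_{I\sm z}(s\circ r_z).
\]
Let $\gamma_z(s)=\partial\log Z_I/\partial s_z$. Taking logarithms and using the definition of the potential, we obtain
\begin{align*}
\log Z_I(s)+\log\gamma_z(s)&\leq x_zs_z+\ip{b^z}{s\circ r_z}+S(I\sm z,b^z)\\
&=\ip{\rho_z(b^z)}s+S(I\sm z,b^z).
\end{align*}
Put $F(s)=\log Z_I(s)-\ip bs$. Averaging over $z$ gives
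\begin{equation}\label{eq:average}
F(s)+\sum_z\theta_z\log\gamma_z(s)\leq\sum_z\theta_z\,S(I\sm z,b^z)\qquad\text{for all }s.
\end{equation}

At a maximum of $F$ we would have $\gamma_z(s)=b_z$, and \eqref{eq:average} would be the assertion. The supremum need not be attained, so we take a limit. For $\varepsilon>0$, let $s^\varepsilon$ maximize $F(s)-\varepsilon\|s\|^2$; it exists because $F$ is continuous and bounded above. Since $F(s^\varepsilon)\geq F(s)-\varepsilon\|s\|^2$ for every $s$, we have $F(s^\varepsilon)\to S(I,b)$ as $\varepsilon\to0$. Moreover $\varepsilon\|s^\varepsilon\|^2\leq S(I,b)-F(0)$, so
\[
\gamma_z(s^\varepsilon)-b_z=2\varepsilon s^\varepsilon_z\longrightarrow0.
\]
On the support of $\theta$ we have $b_z\geq\theta_zx_z>0$. Hence we may put $s=s^\varepsilon$ in \eqref{eq:average} and let $\varepsilon\to0$.
\end{proof}

\begin{corollary}\label{cor:hook}
Let $W$ be a random linear extension of $P$, with any distribution, and let $\bar b_m=\Ee[\,b(W_{\leq m})\mid W_{>m}]$. Write $\bar b_m(z)$ for the $z$-coordinate of this random vector. Then
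\[
\Ee\sum_{m=1}^n\log\bar b_m(W_m)\leq-\log Z_P(0).
\]
\end{corollary}

\begin{proof}
Condition on the tail $W_{>m}$, which determines $I=I_m(W)$ and $\bar b_m\in\qq_I$. Let $\theta$ be the conditional distribution of $W_m$, and let $b^z$ be the value of $\bar b_{m-1}$ when $W_m=z$. Since $\rho_z$ is affine, \eqref{eq:exit} shows that $\bar b_m=\sum_z\theta_z\rho_z(b^z)$. Apply Proposition~\ref{prop:potential} and take expectations:
\[
\Ee\log\bar b_m(W_m)\leq\Ee\,S(I_{m-1}(W),\bar b_{m-1})-\Ee\,S(I_m(W),\bar b_m).
\]
The right-hand sides add up to $-S(P,\bar b_n)$, which is at most $-\log Z_P(0)$ by \eqref{eq:S-bounds}.
\end{proof}

Suppose that the weights are uniform and $W=w$ is deterministic. Join each nonmaximal element to the first letter of $w$ that is larger than it. The numbers $n\bar b_m(w_m)$ are the subtree sizes of the resulting forest, and the corollary says that $|\LL(P)|$ is at most $n!$ divided by their product. This case follows from Knuth's hook formula for forests \cite{Knuth}. The point of the corollary is that the bound survives when the subtree sizes are replaced by their conditional expectations.

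\begin{example}
Let $P$ have the cover relations $\mathsf{a<c}$, $\mathsf{b<c}$ and $\mathsf{b<d}$, with uniform weights. In the coordinates $(\mathsf c,\mathsf d)$, the polytope $\qq_P$ is the segment from $(\frac34,\frac14)$ to $(\frac12,\frac12)$. The first endpoint is the exit vector of $\mathsf{abcd}$ and $\mathsf{bacd}$. The second is the exit vector of $\mathsf{abdc}$, $\mathsf{badc}$ and $\mathsf{bdac}$. For $w=\mathsf{abdc}$ the subtree sizes are $1,1,2,2$, and Corollary~\ref{cor:hook} reads $5\leq24/4$.
\end{example}

\section{Entropy and mixing times}\label{sec:entropy}

We can now bound the entropy that is lost in one promotion.

\begin{theorem}\label{thm:entropy}
For every finite poset $P$, every choice of weights, and every probability distribution $\mu$ on $\LL(P)$,
\[
\KL{\mu K}\nu\leq(1-x_{\min})\,\KL\mu\nu.
\]
\end{theorem}

\begin{proof}
Let $\mu_m$ be the measures of \eqref{eq:flow}, and put
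\[
\hat\mu_m(w)=\frac{\mu_m(w)}{x(I_m(w))}.
\]
The involutions $\tau_1,\dots,\tau_{m-1}$ do not change $I_m(w)$. Hence $\hat\mu_m$ is the probability distribution obtained as follows: draw $W$ from $\mu$, choose $p\in I_m(W)$ with probability proportional to $x_p$, and promote $p$ inside the initial segment $W_{\leq m}$. We will prove the two inequalities
\begin{align}
\KL\mu\nu-\KL{\mu K}\nu&\geq x_{\min}\sum_{m=1}^n\KL\mu{\hat\mu_m},\label{eq:loss}\\
\sum_{m=1}^n\KL\mu{\hat\mu_m}&\geq\KL\mu\nu,\label{eq:factor}
\end{align}
which together give the theorem.

For \eqref{eq:loss}, let $f=\mu/\nu$ and $h_m=\hat\mu_m/\nu=\mu_m/\nu_m$. Dividing \eqref{eq:flow} by $\nu(w)$ and using Proposition~\ref{prop:stationary}, we get
\[
x(I_m(w))\,h_m(w)=x_{w_m}f(w)+x(I_{m-1}(w))\,h_{m-1}(\tau_{m-1}w).
\]
Apply \eqref{eq:bregman} to this identity, multiply by $\nu(w)$, and sum over $w$. Let $T_m=\sum_w\nu_m(w)\varphi(h_m(w))$ and $T_0=0$. Since $\nu_{m-1}$ is invariant under $\tau_{m-1}$, the result is
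\begin{align*}
\sum_w\nu(w)\,x_{w_m}\varphi(f(w))+T_{m-1}-T_m
&\geq x_{\min}\sum_w\nu(w)\,B(f(w),h_m(w))\\
&=x_{\min}\,\KL\mu{\hat\mu_m}.
\end{align*}
Now sum over $m$. We have $\sum_mx_{w_m}=1$ and $T_n=\KL{\mu K}\nu$, so \eqref{eq:loss} follows.

For \eqref{eq:factor}, let $W$ have distribution $\mu$, and define $\bar b_m$ as in Corollary~\ref{cor:hook}. By the description of $\hat\mu_m$, the tail $w_{>m}$ has the same distribution under $\mu$ and $\hat\mu_m$. Moreover, under $\hat\mu_m$ the conditional probability that $w_m=z$, given the tail, is $\bar b_m(z)/x(I_m)$. The data processing inequality for the map $w\mapsto w_{>m-1}$ therefore gives
\[
\KL\mu{\hat\mu_m}\geq\Ee\log\frac{\mu(W_m\mid W_{>m})\;x(I_m(W))}{\bar b_m(W_m)}.
\]
The product over $m$ of the conditional probabilities $\mu(W_m\mid W_{>m})$ is $\mu(W)$. By \eqref{eq:nu}, the product of the numbers $x(I_m(W))$ is $1/(Z_P(0)\nu(W))$. Hence
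\[
\sum_{m=1}^n\KL\mu{\hat\mu_m}\geq\KL\mu\nu-\log Z_P(0)-\Ee\sum_{m=1}^n\log\bar b_m(W_m),
\]
and \eqref{eq:factor} follows from Corollary~\ref{cor:hook}.
\end{proof}

\begin{corollary}\label{cor:mixing}
Let $P$ be any poset with $n$ elements, and let $\varepsilon>0$. Start the random-to-random chain, or the promotion chain with uniform weights, at any linear extension. After
\[
k\geq n\log n+n\log\log n+2n\log(1/\varepsilon)
\]
steps, the total variation distance from the uniform distribution is at most $\varepsilon$. For arbitrary weights, the promotion chain is within $\varepsilon$ of $\nu$ after
\[
k\geq\frac1{x_{\min}}\log\Big(\frac1{\varepsilon^2}\sum_{p\in P}\log\frac1{x_p}\Big)
\]
steps.
\end{corollary}

\begin{proof}
By \eqref{eq:nu} and \eqref{eq:S-bounds}, we have $\nu(w)\geq1/Z_P(0)\geq\prod_px_p$. The initial relative entropy is therefore at most $\sum_p\log(1/x_p)$, which is $n\log n$ for uniform weights. Theorem~\ref{thm:entropy} and Pinsker's inequality give the statements about promotion. For uniform weights $K^*$ is doubly stochastic, so \eqref{eq:M} and the data processing inequality give
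\[
\KL{\mu M}\nu\leq\KL{\mu K}\nu\leq\Big(1-\frac1n\Big)\KL\mu\nu.
\]
The same argument now applies to $M$.
\end{proof}

The order $n\log n$ is best possible for both chains, as the antichain shows \cite{AD,Subag}. For promotion even the leading constant is sharp, because on an antichain this chain is the time reversal of the top-to-random shuffle of \cite{AD}.

We measure running times with unit cost for comparing two elements, for an operation on a counter, and for drawing a uniform element of $P$.

\begin{corollary}\label{cor:sampling}
Let $0<\varepsilon<1$. A linear extension whose distribution is within $\varepsilon$ of uniform can be generated in time $O(n^2\log(n/\varepsilon))$.

Suppose that $P$ is given by its Hasse diagram, that its chains have at most $h$ elements, and that each element has at most $d$ upper covers, where $d\geq1$. Then the time can be reduced to $O(\min(n,hd)\,n\log(n/\varepsilon))$.
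\end{corollary}

\begin{proof}
One linear extension can be found in time $O(n^2)$, and a promotion takes time $O(n)$. So the first statement follows from Corollary~\ref{cor:mixing}.

For the second, represent a linear extension by distinct integer stamps on the elements, increasing along the word. In a promotion, a nonmaximal traveling element stops at the first element larger than itself, which is its upper cover with the smallest stamp. It takes over that stamp, and the cover travels next. A maximal traveling element receives a new stamp, larger than all the others.

The traveling elements form a chain, and distinct elements of a chain have disjoint sets of upper covers. Thus a promotion takes time $O(\min(n,hd))$. The initial topological sort and the final sort by stamps are within the stated bound.
\end{proof}

\begin{example}
Let $P$ be the poset of cells of a skew shape with $n$ cells, $r$ rows and $c$ columns. Here $d\leq2$ and $h\leq r+c-1$, so an almost uniform standard tableau of this shape can be generated in time $O((r+c)\,n\log(n/\varepsilon))$. Each step is a jeu de taquin slide that starts at a uniformly chosen cell.
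\end{example}

\section{The spectral gap}\label{sec:gap}

In this section we assume that $P$ is not a chain, so that $M$ has a second largest eigenvalue $\lambda_2$.

\begin{theorem}\label{thm:gap}
The random-to-random chain on $\LL(P)$ satisfies
\[
\lambda_2\leq\Big(1+\frac1n\Big)\Big(1-\frac2n\Big),
\]
with equality if and only if $P$ is disconnected.
\end{theorem}

By \eqref{eq:M}, the inequality says that $\|A_nf\|^2\leq(n+1)(n-2)\|f\|^2$ for every $f\in\Rr^{\LL(P)}$ orthogonal to the constants. We first split this space according to initial segments.

\subsection{The decomposition by fibers}

Let $U_m$ be the space of functions that are constant on each $m$-fiber. Then $\Rr^{\LL(P)}=U_1\supseteq\cdots\supseteq U_n$, and $U_n$ consists of the constants. By Proposition~\ref{prop:local} and transitivity on each fiber, $U_m$ is the space of functions fixed by $\tau_1,\dots,\tau_{m-1}$. It is stable under $\tau_i$ for all $i\neq m$.

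For $2\leq m\leq n$, let $H_m$ be the orthogonal complement of $U_m$ in $U_{m-1}$, and put $H_1=0$. Write $E_m$ for the orthogonal projection onto $H_m$. The orthogonal involution $\tau_m$ preserves each $H_i$ with $i<m$, preserves $H_m\oplus H_{m+1}$, and fixes $U_{m+1}$ pointwise. Define
\[
\alpha_{m+1}=-E_{m+1}\tau_m|_{H_{m+1}},\qquad R_m=E_{m+1}\tau_m|_{H_m},\qquad\Gamma_{m+1}=m\alpha_{m+1}-1.
\]
The operators $\alpha_{m+1}$ and $\Gamma_{m+1}$ on $H_{m+1}$ are self-adjoint. For $g\in H_{m+1}$ we have $\tau_mg=R_m^*g-\alpha_{m+1}g$, and since $\tau_m$ is an isometry,
\begin{equation}\label{eq:RR}
R_mR_m^*=1-\alpha_{m+1}^2.
\end{equation}
The operator $1+\alpha_{m+1}$ is positive definite. Indeed, it is semidefinite by \eqref{eq:RR}, and a vector in its kernel is fixed by $\tau_1,\dots,\tau_m$, so lies in $U_{m+1}\cap H_{m+1}=0$. Also, $\tau_1$ acts on $H_2$ as $-1$, so $\Gamma_2=0$.

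\begin{proposition}\label{prop:trickle}
For $2\leq m<n$ and $g\in H_{m+1}$,
\begin{equation}\label{eq:trickle}
\ip g{(1+\alpha_{m+1})\Gamma_{m+1}g}=\ip{R_m^*g}{\Gamma_mR_m^*g}+\frac{m-1}2\sum_{w\in\CC_m}\big(g(w)-g(\tau_mw)\big)^2.
\end{equation}
Consequently, every $\Gamma_m$ is positive semidefinite.
\end{proposition}

\begin{proof}
Write $\sigma=\tau_{m-1}$, $\tau=\tau_m$, $\alpha=\alpha_{m+1}$ and $R=R_m$. We have $\sigma g=g$. By Proposition~\ref{prop:three}, the function $(1-\sigma)\tau g$ vanishes on $\CC_m$. On the complement of $\CC_m$ it equals
\[
\tau g-\sigma\tau\sigma g=\tau\sigma g-\tau\sigma\tau g=\tau\sigma(1-\tau)g.
\]
Hence the sum over $\CC_m$ in \eqref{eq:trickle} is $\|(1-\tau)g\|^2-\|(1-\sigma)\tau g\|^2$.

The first of these terms is $2\ip g{(1+\alpha)g}$. Since $\sigma$ fixes $H_{m+1}$, the second is
\[
\|(1-\sigma)R^*g\|^2=2\ip{R^*g}{(1+\alpha_m)R^*g}.
\]
Now use $(m-1)(1+\alpha_m)=\Gamma_m+m$ and \eqref{eq:RR}. They show that the right-hand side of \eqref{eq:trickle} is the quadratic form of
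\[
(m-1)(1+\alpha)-m(1-\alpha^2)=(1+\alpha)(m\alpha-1),
\]
as claimed. The last assertion follows by induction from $\Gamma_2=0$, because $1+\alpha$ is positive definite and commutes with $\Gamma_{m+1}$.
\end{proof}

\subsection{A quadratic potential}

In place of the potential of Section~\ref{sec:exit}, we use
\[
\Phi_m(\beta)=\sup_{g\in H_m}\big(2\ip\beta g-\ip g{\Gamma_mg}\big)\in[0,\infty],\qquad\beta\in H_m.
\]
Replacing $g$ by $g+v$ shows that, for every $v\in H_m$,
\begin{equation}\label{eq:shift}
\Phi_m(\beta+\Gamma_mv)=\Phi_m(\beta)+2\ip\beta v+\ip v{\Gamma_mv}.
\end{equation}

\begin{proposition}\label{prop:Phi}
For $2\leq m<n$ and $\beta\in H_m$,
\[
\frac{\Phi_{m+1}(R_m\beta)}{m+1}\leq\frac{\Phi_m(\beta)}m+\frac{\|\beta\|^2}{m(m+1)}.
\]
\end{proposition}

\begin{proof}
We may assume that $\Phi_m(\beta)$ is finite. Write $\alpha=\alpha_{m+1}$, $\Gamma=\Gamma_{m+1}$ and $R=R_m$. Given $g\in H_{m+1}$, put $v=(1+\alpha)^{-1}g$, so that $mg-(m+1)v=\Gamma v$. Testing $\Phi_m(\beta)$ with the vector $R^*v$, we obtain
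\begin{align*}
&m\big(2\ip{R\beta}g-\ip g{\Gamma g}\big)-(m+1)\Phi_m(\beta)-\|\beta\|^2\\
&\qquad\leq2\ip\beta{R^*\Gamma v}-\|\beta\|^2+(m+1)\ip{R^*v}{\Gamma_mR^*v}-m\ip g{\Gamma g}\\
&\qquad\leq\|R^*\Gamma v\|^2+(m+1)\ip v{(1+\alpha)\Gamma v}-m\ip v{(1+\alpha)^2\Gamma v},
\end{align*}
where the last step uses \eqref{eq:trickle}. By \eqref{eq:RR}, the last line is the value at $v$ of the quadratic form of
\[
(1+\alpha)\,\Gamma\,\big((1-\alpha)\Gamma+m+1-m(1+\alpha)\big)=-\alpha(1+\alpha)\Gamma^2.
\]
This operator is negative semidefinite, since $\alpha=(1+\Gamma)/m$ is positive definite. Taking the supremum over $g$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

\begin{proof}[Proof of the inequality]
Let $f$ be orthogonal to the constants, and put
\[
f_m=E_mf,\qquad\beta_m=E_mA_mf.
\]
The operator $A_m$ acts on $U_m$ as multiplication by $m$, and it preserves the orthogonal complement of $U_m$. So for $m<n$, the component of $A_mf$ in $H_m\oplus H_{m+1}$ is $\beta_m+mf_{m+1}$. By \eqref{eq:A}, there is a vector $y_m\in H_m$ such that
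\begin{equation}\label{eq:step}
\tau_m(\beta_m+mf_{m+1})=y_m+(\beta_{m+1}-f_{m+1}),\qquad E_mA_{m+1}f=f_m+y_m.
\end{equation}
Projecting the first equation onto $H_{m+1}$, and then comparing the norms of its two sides, we get
\begin{align}
R_m\beta_m&=\beta_{m+1}+\Gamma_{m+1}f_{m+1},\label{eq:beta}\\
\|y_m\|^2&=(m^2-1)\|f_{m+1}\|^2+2\ip{\beta_{m+1}}{f_{m+1}}+\|\beta_m\|^2-\|\beta_{m+1}\|^2.\label{eq:energy}
\end{align}
In particular, $\beta_1=\beta_2=0$.

For $k>m$ the involution $\tau_k$ commutes with $E_m$, so $E_mA_{k+1}f=f_m+\tau_kE_mA_kf$. Starting from \eqref{eq:step}, the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:CS}
\|E_mA_nf\|^2\leq\big((n-m)\|f_m\|+\|y_m\|\big)^2\leq(n+1)\Big((n-m)\|f_m\|^2+\frac{\|y_m\|^2}{m+1}\Big)
\end{equation}
for $1\leq m<n$. The remaining component of $A_nf$ is $E_nA_nf=\beta_n$. Summing over $m$ and substituting \eqref{eq:energy}, we find that
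\begin{equation}\label{eq:total}
\frac{\|A_nf\|^2}{n+1}\leq(n-2)\|f\|^2+\sum_{m=2}^n\Big(\frac{2\ip{\beta_m}{f_m}}m-\frac{\|\beta_m\|^2}{m(m+1)}\Big).
\end{equation}

It remains to bound the last sum. By \eqref{eq:beta}, \eqref{eq:shift} and Proposition~\ref{prop:Phi}, for $2\leq m<n$ we have
\[
\frac{\Phi_{m+1}(\beta_{m+1})+2\ip{\beta_{m+1}}{f_{m+1}}+\ip{f_{m+1}}{\Gamma_{m+1}f_{m+1}}}{m+1}
\leq\frac{\Phi_m(\beta_m)}m+\frac{\|\beta_m\|^2}{m(m+1)}.
\]
Since $\Phi_2(\beta_2)=0$, all the numbers $\Phi_m(\beta_m)$ are finite, and these inequalities telescope. Combining their sum with \eqref{eq:total} and $\Phi_n(\beta_n)\geq0$ yields
\begin{equation}\label{eq:final}
\frac{\|A_nf\|^2}{n+1}\leq(n-2)\|f\|^2-\sum_{m=2}^n\frac{\ip{f_m}{\Gamma_mf_m}}m.
\end{equation}
By Proposition~\ref{prop:trickle}, the right-hand side is at most $(n-2)\|f\|^2$.
\end{proof}

\begin{proof}[Proof of the equality criterion]
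Suppose first that $P$ is disconnected, and let $Q$ be a component. Every $\tau_i$ acts as an adjacent transposition on the binary word that records the positions of the elements of $Q$. This word therefore evolves by ordinary random-to-random shuffling.

In that shuffle, consider a card with position $i$ and centered position $c=i-(n+1)/2$. If it is the card removed, its new centered position has mean $0$. Otherwise, removing a uniform other card multiplies its mean centered position by $(n-2)/(n-1)$, and reinserting that card multiplies it by $(n+1)/n$. The new centered position thus has mean $c\,(n-2)(n+1)/n^2$. It follows that the nonzero function
\[
w\longmapsto\sum_{i:\,w_i\in Q}\Big(i-\frac{n+1}2\Big)
\]
is an eigenfunction of $M$ with the required eigenvalue.

Conversely, suppose that $f\neq0$ is orthogonal to the constants and that $\|A_nf\|^2=(n+1)(n-2)\|f\|^2$. By \eqref{eq:final} we have $\Gamma_mf_m=0$ for all $m$, and then $\beta_m=0$ for all $m$ by \eqref{eq:beta}. Equality in \eqref{eq:CS} requires $\|y_m\|=(m+1)\|f_m\|$, while \eqref{eq:energy} gives $\|y_m\|^2=(m^2-1)\|f_{m+1}\|^2$. So $f_n=0$ would force $f=0$. Thus $f_n$ is a nonzero vector in the kernel of $\Gamma_n$.

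Define $g_n=f_n$, and $g_i=\tau_ig_{i+1}$ for $i<n$. Then $g_i(w)$ depends only on $w_i,\dots,w_n$, so $g_{m+1}-E_{m+1}g_{m+1}$ lies in $U_{m+1}$ and is fixed by $\tau_m$. It follows that $E_mg_m=R_m^*E_{m+1}g_{m+1}$. Apply \eqref{eq:trickle} to $E_{m+1}g_{m+1}$ for $m=n-1,\dots,2$ in turn. At each stage the left-hand side vanishes, and so do both of the nonnegative terms on the right. Hence $\Gamma_mE_mg_m=0$, and $\tau_mg_{m+1}=g_{m+1}$ on $\CC_m$.

Since $\tau_{m-1}g_{m+1}=g_{m+1}$, we deduce that
\[
\tau_m\tau_{m-1}\tau_mg_{m+1}=\tau_{m-1}\tau_mg_{m+1}.
\]
Indeed, both sides equal $g_{m+1}$ on $\CC_m$, and elsewhere they agree by the braid relation. In other words, $\tau_mg_{m-1}=g_{m-1}$. Because distant involutions commute, downward induction on $i$ shows that $\tau_jg_i=g_i$ for all $j>i$. The same is clear for $j<i-1$. So $\tau_j$ exchanges $g_j$ with $g_{j+1}$ and fixes all the other $g_i$.

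For $p=w_i$, define $\kappa(p,w)=g_i(w)$. By the previous paragraph, $\kappa(p,\tau_jw)=\kappa(p,w)$ whenever $\tau_jw\neq w$. Hence $\kappa(p,w)=\kappa(p)$ does not depend on $w$. If $q$ covers $p$, choose $w$ and $i$ with $w_i=p$ and $w_{i+1}=q$. Then $\tau_iw=w$, so
\[
\kappa(p)=g_i(w)=g_{i+1}(w)=\kappa(q).
\]
Thus $\kappa$ is constant on each component of $P$. But $f_n(w)=\kappa(w_n)$ is not a constant function, so $P$ is disconnected.
\end{proof}

\end{document}
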